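\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{sub}[lemma]{}

\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\kh}{{\mathcal H}}
\newcommand{\ki}{{\mathcal I}}
\newcommand{\kk}{{\mathcal K}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\tg}{\widetilde g}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ct}{ct}

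\begin{document}

\title[Singularities of the Hilbert Scheme of Space Curves]{On the
Singularities of the Hilbert Scheme of Space Curves in Positive
Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over a field of characteristic $p>0$ the equations of the
versal deformation space of any coherent sheaf on $\P^3$ satisfy a
differential condition of order $p-1$. For every $p$ we then exhibit
cones over smooth hypersurfaces of degree $p^2$ which violate this
condition. Their singularities occur neither on the Hilbert scheme of
space curves nor on the Hilbert scheme of points of a smooth threefold,
not even up to smooth factors and retractions. Hence Murphy's law fails
for both schemes over every field of positive characteristic, already
for isolated hypersurface singularities. This answers two questions of
Vakil in each characteristic $p>0$.
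\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1962 D.~Mumford \cite{Mum} found a generically non-reduced component
of the Hilbert scheme of smooth curves in $\P^3$. This example is at the
origin of the principle that Hilbert schemes are as singular as one can
imagine. R.~Vakil \cite{Vak} made the principle precise. Two pointed
schemes have the same {\sl singularity type} if they are connected by a
chain of smooth morphisms, and a moduli space satisfies {\sl Murphy's
law} if every singularity type of finite type over $\Z$ occurs on it.
Over a field of characteristic $p$ one asks only for the singularities
of finite type over $\F_p$.

Vakil proved the law for smooth curves in projective spaces of unbounded
dimension and for surfaces in $\P^4$. J.~Jelisiejew \cite{Jel} proved it
for points in $\A^{16}$ {\sl up to retraction}, which means that the
given singularity type is only required to occur on a retract of an open
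subset. Vakil asked in \cite[section 2]{Vak} whether the law holds for
the Hilbert scheme of curves in $\P^3$ and for the Hilbert scheme of
points of a smooth threefold. Many singular points of the former are
known, see for example M.~Martin-Deschamps and D.~Perrin \cite{MDP} and
J.~O.~Kleppe \cite{Kle}.

In this paper we show that both questions have a negative answer over
every field of positive characteristic. The missing singularities are
not exotic. They include cones over smooth hypersurfaces, which are
normal and lift to characteristic $0$.

The restriction is expressed by the $p$-derivation. Let $k$ be an
algebraically closed field of characteristic $p>0$, let $W$ be its ring
of Witt vectors, and let $P=W[[x_1,\dots,x_s]]$. Let $\varphi$ be the
endomorphism of $P$ which is the Frobenius on $W$ and sends $x_i$ to
$x_i^p$, and put
\[
\delta(f)=\frac{\varphi(f)-f^p}{p}\,.
\]
Our results are collected in the following theorem, in which $e_j$
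denotes the $j$-th elementary symmetric polynomial.

\begin{theorem}\label{main}
Let $R$ be the completed local ring of $\Hilb(\P^3_W)$ at a $k$-point,
or a versal deformation ring over $W$ of a coherent sheaf on $\P^3_k$.
\begin{itemize}\itemsep3pt
\item[(1)] For every presentation $R=P/J$ and every $f\in J$,
\[
\delta(f)\ \in\ pP+J+\big(\,\partial^\alpha f\ :\ 1\le|\alpha|\le p-1\,\big).
\]
\item[(2)] Let $n\ge 2p^3-1$, let $h_1,\dots,h_n\in k[y_1,\dots,y_n]$ be
any forms of degree $p^2-p-1$, and let
\[
F=e_{p^2}(y_1,\dots,y_n)+\sum_{i=1}^n y_i^{p+1}h_i .
\]
Then $k[[y_1,\dots,y_n]]/(F)$ is not a retract of any power series ring
over $R/pR$. For general $h_i$ the hypersurface $\{F=0\}\subset\P^{n-1}$
is smooth.
\item[(3)] Over $k$, Murphy's law fails for the Hilbert scheme of curves
in $\P^3$, for the whole of $\Hilb(\P^3)$, for the versal deformation
spaces of coherent sheaves on $\P^3$, and for the Hilbert schemes of
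points of smooth threefolds. It fails even up to retraction, and even
for isolated hypersurface singularities.
\end{itemize}
\end{theorem}

Condition (1) is empty for an equation which has order less than $p$
modulo $p$. It therefore gives no information on a fixed singularity as
$p$ tends to infinity, and we do not decide Vakil's questions in
characteristic $0$.

In section 2 we reduce (1) to vector bundles. For a bundle, Serre
duality attaches to the equation $f$ a first order deformation which is
constant along the coordinate tetrahedron. We show in section 4 that it
integrates to a deformation modulo $t^p$ on the locus where the
derivatives of $f$ of order less than $p$ vanish. In section 5 we
identify $\delta(f)$ with the value of a universal $3$-cocycle on this
deformation. The main point, proved in section 3 with the Cartier
operator, is that this cocycle is a coboundary on $\GL_r(k[t]/t^p)$.
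Parts (2) and (3) are deduced in section 6.

Several ingredients come from elsewhere. The cocycle is built from the
Witt vector class of $\GL_r$, see \cite{FS} and \cite{vdK}. The same
class governs the lifting of Galois representations, cf.\ \cite{Sca}.
The vanishing statement in section 3 is modelled on the behaviour of the
$K$-groups of the rings $k[t]/t^n$ as $n$ varies, see \cite{HM} and
\cite{Hes}, but our proof uses no $K$-theory. Deformations relative to
an anticanonical divisor go back to \cite{DT}. Finally, the class of
$\delta(f)$ modulo $p$-th powers and derivatives appears in
M.~Zdanowicz's criterion \cite{Zda} for lifting the Frobenius of a
hypersurface.

\vskip3mm

{\bf Notations.} The symbols $k,W,P,\varphi,\delta$ keep the above
meaning, and $\fm=(p,x_1,\dots,x_s)$. An Artin ring is a local Artinian
$W$-algebra with residue field $k$. An algebra $S$ is a retract of $S'$
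if there are algebra homomorphisms $S\to S'\to S$ composing to the
identity. For a matrix $a$ we denote by $a^{(p)}$ the matrix of the
$p$-th powers of its entries.

We write $X=\P^3_k$ and $X_B=\P^3_B$, with coordinates $T_0,\dots,T_3$,
standard charts $U_i$ and tetrahedron $D=\{T_0T_1T_2T_3=0\}$. The ideal
sheaf $\ko(-D)$ is the canonical sheaf. For a ring or module $B$ we let
$B[U_{i_0\dots i_n}]$ be the Laurent polynomials with coefficients in
$B$ which are regular on $U_{i_0}\cap\dots\cap U_{i_n}$. The constant
term
\[
\ct\colon B[U_{0123}]\to B
\]
vanishes on the sections of $\ko(-D)$ over each triple intersection
$U_{ijl}$, and it induces the isomorphism $H^3(X_B,\ko(-D))\cong B$.

\section{Versal rings of sheaves}

Let $\kf$ be a coherent sheaf on $X$. Let $R=P/J$ be equipped with a
compatible system of flat deformations of $\kf$ over the rings
$R/\fm^NR$. Any homomorphism from $R$ to an Artin ring $A$ then induces
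a deformation $\kf_A$. We call $R$ {\bf versal} for $\kf$ if the
following holds. For each surjection $A'\to A$ of Artin rings, each
$R\to A$ and each flat lift $\kf'$ of $\kf_A$ to $A'$, there is a lift
$R\to A'$ such that $\kf_{A'}$ and $\kf'$ are isomorphic as lifts of
$\kf_A$.

A power series ring over a versal ring is again versal. All versal rings
of $\kf$ are power series rings over one minimal versal ring, see
\cite{Sch} and \cite{Stacks}. So if $R$ and $R'$ are both versal for
$\kf$, then $R$ is a retract of a power series ring over $R'$.

The next two lemmas are standard. In both we use that a lift to $A'$ of
an injection of $A$-flat sheaves with flat cokernel is again injective
with flat cokernel.

\begin{lemma}\label{hilb}
The completed local ring of $\Hilb(\P^3_W)$ at a subscheme
$Z\subsetneq X$ is versal for the ideal sheaf $\ki$ of $Z$.
\end{lemma}

\begin{proof}
Let $\ki_A\subset\ko_{X_A}$ be the ideal of a deformation of $Z$, and
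let $\ki'$ be a flat lift of the sheaf $\ki_A$ to $A'$. We have to lift
the inclusion. The sheaf $\ki'$ is invertible on an open set $U$ whose
complement has codimension at least $2$. It has a finite locally free
resolution, and its determinant is some $\ko_{X_{A'}}(-d)$. Thus
$\ki'|_U\cong\ko(-d)|_U$. Sections of line bundles on $X_{A'}$ extend
over the complement of $U$, so
\[
\Hom(\ki',\ko_{X_{A'}})=H^0(U,\ko_{X_{A'}}(d))=H^0(X_{A'},\ko(d)).
\]
The same holds over $A$, and the restriction map is surjective.
\end{proof}

At the remaining point $Z=X$ the local ring is $W$, which is versal for
$\ko_X$.

\begin{lemma}\label{bundle}
Every versal ring of a coherent sheaf on $X$ is a retract of a versal
ring of a vector bundle on $X$.
\end{lemma}

\begin{proof}
Given $\kf$, choose $a$ with $H^1(\kf(a))=H^1(\kf(a-4))=0$ and an exact
sequence
\[
0\to\kk\to\ko_X(-a)^m\to\kf\to0,\qquad \kk\ne0 .
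\]
Let $R'$ be the completed local ring of the Quot scheme over $W$ at this
quotient. The obstruction to lifting the surjection along a small
extension lies in a sum of copies of $H^1(\kf(a))=0$. Hence $R'$ is
versal for $\kf$. The obstruction to lifting the injection lies in a sum
of copies of
\[
\Ext^1(\kk,\ko_X(-a))\cong\Ext^2(\kf,\ko_X(-a))\cong H^1(\kf(a-4))^\ast=0 .
\]
Hence $R'$ is also versal for $\kk$. It follows that every versal ring
of $\kf$ is a retract of a versal ring of $\kk$. After three such steps
the kernel is locally free.
\end{proof}

\begin{lemma}\label{retract}
Let $\Lambda$ be $W$ or $k$, and let $S=\Lambda[[x]]/J$ be a retract of
a complete Noetherian local $\Lambda$-algebra $S'$. Then there is a
presentation $S'=\Lambda[[x,z]]/J'$ such that $J\subset J'$ and such
that the substitution $z=0$ maps $J'$ into $J$.
\end{lemma}

\begin{proof}
Map the variables $x$ to their images under $S\to S'$, and the variables
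$z$ to generators of the kernel of $S'\to S$.
\end{proof}

The substitution $z=0$ commutes with $\delta$. So statement (1) of
theorem \ref{main} passes to retracts, and {\sl it suffices to prove it
for versal rings of vector bundles}.

\section{A cocycle on the general linear group}

\begin{sub}\label{cochains}{\bf Matrix cochains.}
Let $g=(g_{ij})_{i<j}$ be a family of invertible $r\times r$ matrices
with $g_{ij}g_{jl}=g_{il}$. A matrix $n$-cochain is a family of
$r\times r$ matrices $c_{i_0\dots i_n}$ with $i_0<\dots<i_n$. Writing
$0,1,\dots$ for $i_0,i_1,\dots$, we put
\begin{align*}
(\partial_gc)_{0\dots n+1}&=g_{01}c_{1\dots n+1}
 +\sum_{\nu=1}^n(-1)^\nu c_{0\dots\widehat\nu\dots n+1}
 +(-1)^{n+1}c_{0\dots n}\,g_{n,n+1},\\
(c\cup c')_{0\dots n+m}&=c_{0\dots n}\,c'_{n\dots n+m},\qquad\quad
(\Tr_gc)_{0\dots n}=\tr(c_{0\dots n}\,g_{0n}^{-1}).
\end{align*}
Then $\partial_g$ satisfies the Leibniz rule, and
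$\Tr_g\partial_g=\partial\Tr_g$, where $\partial$ is the ordinary
alternating sum. If $g$ is the family of transition matrices of a bundle
$\ke$, this is the \v Cech complex of $\ke nd(\ke)$. In characteristic
$p$ the family $g^{(p)}$ is again multiplicative, and $c^{(p)}$ is a
cocycle for $g^{(p)}$ whenever $c$ is a cocycle for $g$.

The expression
\[
w(a,b)=\frac{(ab)^{(p)}-a^{(p)}b^{(p)}}{p}
\]
is a matrix of integral polynomials in the entries of $a$ and $b$. It
satisfies
$a^{(p)}w(b,c)-w(ab,c)+w(a,bc)-w(a,b)c^{(p)}=0$. Therefore, in
characteristic $p$, the matrices $w_{ijl}=w(g_{ij},g_{jl})$ form a
$2$-cocycle $w$ for $g^{(p)}$.
\end{sub}

\begin{sub}{\bf The truncated arc group.}
Let $G=\GL_r$ over $\F_p$, and let $H$ be the smooth affine group with
$H(B)=\GL_r(B[t]/t^p)$. We view a point of $G^n$ as a multiplicative
family $(g_{ij})_{0\le i<j\le n}$. A point of $H^n$ is then a
multiplicative family
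\[
g_{ij}(t)=g_{ij}+\eta_{ij}\,t+\cdots,
\]
and $\eta$ is a $1$-cocycle for $g$. Omitting indices defines the face
maps of the nerves. We obtain complexes $\Omega^j(G^\bullet)$ and
$\Omega^j(H^\bullet)$ of global forms, with differential $\partial$. The
second one is graded by {\bf weight}, where the coefficient of $t^m$ in
$g_{ij}(t)$ has weight $m$. The function
\[
\gamma=\Tr_{g^{(p)}}\big(w\cup\eta^{(p)}\big)\ \in\ \ko(H^3)
\]
is a $3$-cocycle of weight $p$. It depends only on $g$ and $\eta$.
\end{sub}

\begin{proposition}\label{key}
There is a function $h\in\ko(H^2)$ of weight $p$ with
$\gamma=\partial h$.
\end{proposition}

We use two known facts. The first is the vanishing
\begin{equation}\label{totaro}
H^i(\Omega^j(G^\bullet))=0\qquad\text{for } i\ne j,
\end{equation}
see B.~Totaro \cite[corollary 2.2 and theorem 4.1]{Tot}. It is needed
only for $j=0,1$.

The second is Cartier's theorem \cite[theorem 7.2]{Katz}. Let $Z^j$ and
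$B^j$ denote the closed and the exact $j$-forms on a smooth affine
$\F_p$-scheme. Then $Z^0$ consists of the $p$-th powers, and there are
functorial exact sequences
\[
0\to B^j\to Z^j\xrightarrow{\ C\ }\Omega^j\to0,
\]
where $C$ sends $a^p(b_1\cdots b_j)^{p-1}db_1\wedge\dots\wedge db_j$ to
$a\,db_1\wedge\dots\wedge db_j$. On $H^n$ the operator $C$ maps the
closed forms of weight $p$ onto the forms of weight $1$.

\begin{lemma}\label{closed}
Every cocycle in $\Omega^2(G^2)$ is the image under $C$ of a cocycle in
$Z^2(G^2)$.
\end{lemma}

\begin{proof}
It suffices to show that $H^3(B^2(G^\bullet))=0$. Apply \eqref{totaro}
successively to
\begin{gather*}
0\to\ko\xrightarrow{\,a\mapsto a^p\,}\ko\to B^1\to0,\qquad
0\to B^1\to Z^1\to\Omega^1\to0,\\
0\to Z^1\to\Omega^1\to B^2\to0 .
\end{gather*}
This gives $H^i(B^1)=0$ for $i\ge1$, then $H^i(Z^1)=0$ for $i\ge2$, and
finally $H^i(B^2)=0$ for $i\ge2$.
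\end{proof}

Let $S=\ko(H^n)$. The tautological point of $G^n$ over $S[t]/t^p$ pulls
a form $\omega\in\Omega^2(G^n)$ back to a $2$-form on $S[t]/t^p$.
Because $d(t^p)=0$, this form can be written uniquely as
\[
\sum_{m=0}^{p-1}\omega_m\,t^m+\sum_{m=0}^{p-1}\rho_m(\omega)\wedge t^m\,dt,
\qquad \omega_m\in\Omega^2_S,\quad\rho_m(\omega)\in\Omega^1_S .
\]
The maps $\rho_m$ commute with $\partial$, and $\rho_m(\omega)$ has
weight $m+1$.

\begin{lemma}\label{residue}
If $\omega$ is closed, then $\rho_{p-1}(\omega)$ is closed and
$C\rho_{p-1}(\omega)=\rho_0(C\omega)$.
\end{lemma}

\begin{proof}
The $t$-derivative of a polynomial of degree less than $p$ has no term
in $t^{p-1}$. Hence the coefficient of $t^{p-1}dt$ in an exact $2$-form
on $S[t]/t^p$ is exact. This settles the case of an exact $\omega$.

It remains to treat $\omega=a^p(bc)^{p-1}db\wedge dc$. Write
$b(t)=\sum b_mt^m$ for the pullback of $b$, and similarly for $a$ and
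$c$. Then $a(t)^p=a_0^p$. In any $\F_p$-algebra the expression
$b^{p-1}db$ is additive in $b$ modulo exact forms. Since $t^p=0$, we get
\[
b(t)^{p-1}db(t)\equiv b_0^{p-1}db_0+b_1^p\,t^{p-1}dt
\]
modulo exact forms, and likewise for $c$. Consequently
\[
\rho_{p-1}(\omega)\equiv
a_0^p\big(c_1^p\,b_0^{p-1}db_0-b_1^p\,c_0^{p-1}dc_0\big)\pmod{B^1}.
\]
This form is closed, and $C$ maps it to
$a_0(c_1db_0-b_1dc_0)=\rho_0(a\,db\wedge dc)$.
\end{proof}

\begin{lemma}\label{atiyah}
The form $\alpha=\Tr_g(dg\cup\eta)\in\Omega^1(H^2)$ is the image under
$C$ of a cocycle $\alpha'\in Z^1(H^2)$ of weight $p$.
\end{lemma}

\begin{proof}
a) We first write down the Bott--Shulman cocycle \cite{BSS} of the
second Chern class. We do this over $\Z$ in order to include $p=2$. On
$G^n_\Z$ let $V$ be the free module of rank $r$ with frames indexed by
$0,\dots,n$ and transition matrices $g_{ij}$. Let $\theta_{ij}$ be the
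$1$-form with values in $\End V$ whose matrix in the frame $i$ is
$dg_{ij}\,g_{ij}^{-1}$. Then $\theta_{02}=\theta_{01}+\theta_{12}$. Let
$\beta_i$ be the bilinear form on $\End V$ given in the frame $i$ by
\[
\beta_i(x,y)=\sum_{\mu<\nu}(x_{\mu\mu}y_{\nu\nu}-x_{\mu\nu}y_{\nu\mu}).
\]
Then $\beta_i(x,x)=\tr\Lambda^2x$ does not depend on $i$. So
$\beta_0-\beta_1$ is alternating, and
\[
\sigma(x,y):=\beta_i(x,y)+\beta_i(y,x)=\tr x\,\tr y-\tr(xy).
\]
We apply these bilinear forms to differential forms by means of the
wedge product. Since $\beta_0-\beta_1$ is alternating, the form
\[
c=\beta_0(\theta_{01},\theta_{12})
 +\tfrac12(\beta_0-\beta_1)(\theta_{12},\theta_{12})
\]
is defined over $\Z$. Expanding $\theta_{02}=\theta_{01}+\theta_{12}$
gives
\[
2c=\sigma(\theta_{01},\theta_{12})
 -\partial\big(\beta_0(\theta_{01},\theta_{01})\big).
\]
The right hand side is a cocycle and $\Omega^2(G^3_\Z)$ has no torsion,
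so $c$ is a cocycle. We now reduce it modulo $p$.

b) Modulo $t$, the pullback of $\theta_{ij}$ is $\theta_{ij}+v_{ij}dt$.
Here $v_{ij}$ has the matrix $\eta_{ij}g_{ij}^{-1}$ in the frame $i$,
and $v_{02}=v_{01}+v_{12}$. Therefore
\begin{align*}
\rho_0(c)&=\beta_0(\theta_{01},v_{12})-\beta_0(v_{01},\theta_{12})
 +(\beta_0-\beta_1)(\theta_{12},v_{12}).
\intertext{For $\kappa=\beta_0(v_{01},\theta_{01})\in\Omega^1(H)$ we have}
\partial\kappa&=(\beta_1-\beta_0)(v_{12},\theta_{12})
 -\beta_0(v_{01},\theta_{12})-\beta_0(v_{12},\theta_{01}).
\end{align*}
The difference of the two expressions is $\sigma(\theta_{01},v_{12})$.
Moreover,
$\tr(\theta_{01}v_{12})=\tr(dg_{01}\,\eta_{12}\,g_{02}^{-1})=\alpha$.
Hence
\[
\alpha=\tr\theta_{01}\cdot\tr v_{12}-\rho_0(c)+\partial\kappa .
\]

c) Each of the three terms is the image under $C$ of a closed cocycle of
weight $p$. For the first one take $\tr\theta_{01}\cdot(\tr v_{12})^p$,
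and note that $\tr\theta_{01}=d\log\det g_{01}$ is fixed by $C$. For the
second one choose a closed cocycle $c'$ with $Cc'=c$ by lemma
\ref{closed}, and take $\rho_{p-1}(c')$, using lemma \ref{residue}. For
the third one take $\partial\kappa'$, where $\kappa'$ is closed of
weight $p$ with $C\kappa'=\kappa$.
\end{proof}

\begin{proof}[Proof of proposition \ref{key}]
Let $\psi_{ij}$ be obtained from the matrix $g_{ij}$ by replacing each
entry $a$ by $a^{p-1}da$. Differentiating the definition of $w$ over
$\Z$ gives
\[
dw_{012}=\psi_{02}-\psi_{01}\,g_{12}^{(p)}-g_{01}^{(p)}\psi_{12},
\]
that is, $dw=-\partial_{g^{(p)}}\psi$. So the form
$\alpha''=\Tr_{g^{(p)}}(\psi\cup\eta^{(p)})$ satisfies
$\partial\alpha''=-d\gamma$. It is closed of weight $p$, and
$C\alpha''=\alpha$.

With $\alpha'$ as in lemma \ref{atiyah} we obtain
$\alpha''-\alpha'=dh_1$ for a function $h_1$ of weight $p$. Because
$\partial\alpha'=0$, it follows that $d(\gamma+\partial h_1)=0$. Thus
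\[
\gamma+\partial h_1=z^p
\]
with a function $z\in\ko(H^3)$ of weight $1$, and $z$ is a cocycle since
$H^4$ is reduced. The map $a\,db\mapsto a_0b_1$ identifies
$\Omega^1(G^\bullet)$ with the part of weight $1$ of $\ko(H^\bullet)$.
By \eqref{totaro} we have $z=\partial y$ with $y$ of weight $1$. Now
$h=y^p-h_1$ has the required property.
\end{proof}

\section{The deformation attached to an equation}

Let $R=P/J$ be versal for a vector bundle $\ke$ of rank $r$ on $X$, and
let $f\in J$. In proving (1) we may assume that the ideal occurring
there is not the unit ideal. Fix $N\ge p$ and put
\[
J_N=J+\fm^N,\qquad
I_n=pP+J+\fm^{N+1-n}+(\partial^\alpha f: 1\le|\alpha|\le n)
\]
for $0\le n\le p-1$. We shall work with
\[
A=P/I_1,\qquad \bar A=P/I_{p-1},\qquad M=J_N/I_1J_N .
\]
Here $A$ is an Artinian $k$-algebra, $\bar A$ is a quotient of $A$, and
$M$ is a finite $A$-module.

By the Quillen--Suslin theorem $\ke$ is trivial on each $U_i$, and hence
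so is its deformation over $P/J_{N+1}$. We lift the transition matrices
of this deformation to matrices $\tg_{ij}$ with entries in $P[U_{ij}]$,
and we denote their reductions to $A$ by $g_{ij}$. The matrices
\[
o_{ijl}=\tg_{ij}\,\tg_{jl}-\tg_{il}
\]
have coefficients in $J_{N+1}$. Their images form a $2$-cocycle $o$ for
$g$ with coefficients in $M$.

\begin{lemma}\label{dual}
There is a $1$-cocycle $\eta$ for $g$, with entries in $\ko_{X_A}(-D)$,
such that
\[
f=\ct\Tr_g(o\cup\eta)\quad\text{in } M .
\]
\end{lemma}

\begin{proof}
Otherwise there is a $k$-linear form $\mu$ on $M$ with $\mu(f)\ne0$
which vanishes on all elements $\ct\Tr_g(o\cup\eta)$. Let
$A^\vee=\Hom_k(A,k)$, and let $\lambda\colon M\to A^\vee$ be the
$A$-linear map with $\lambda(m)(a)=\mu(am)$. Then $\lambda(f)\neq 0$.

Put $\kh=\ke nd(\ke_A)$. The trace, followed by evaluation at $1\in A$,
makes $\kh\otimes_AA^\vee$ and $\kh$ dual vector bundles on $X$. By the
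choice of $\mu$, the class of $\lambda(o)$ in
$H^2(X,\kh\otimes_AA^\vee)$ pairs to zero with all of $H^1(X,\kh(-D))$.
By Serre duality $\lambda(o)=\partial_gu$ for some $1$-cochain $u$.

Let $R_\lambda$ be the square zero extension of $P/J_N$ by $A^\vee$
obtained from $P/I_1J_N$ by pushing out along $\lambda$. Over
$R_\lambda$ the matrices $\tg_{ij}-u_{ij}$ are multiplicative, so the
deformation of $\ke$ over $P/J_N$ lifts to $R_\lambda$. By versality
$R\to P/J_N$ lifts to a homomorphism $R\to R_\lambda$.

The natural map $P\to R_\lambda$ sends $f$ to $\lambda(f)$, while the
composite $P\to R\to R_\lambda$ sends $f$ to $0$. Their difference is a
continuous $W$-derivation $\Delta\colon P\to A^\vee$. Since
$\partial f/\partial x_i\in I_1$, we get
\[
\lambda(f)=\sum_i\frac{\partial f}{\partial x_i}\,\Delta(x_i)=0,
\]
a contradiction.
\end{proof}

We fix such a cocycle $\eta$. The matrices $g_{ij}+\varepsilon\eta_{ij}$
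define a first order deformation of $\ke_A$ which is constant along $D$.
Over $\bar A$ it can be integrated.

\begin{lemma}\label{flow}
There is a multiplicative family of matrices
\[
g_{ij}(t)=g_{ij}+\eta_{ij}\,t+\cdots\ \in\
\GL_r\big(\bar A[U_{ij}][t]/t^p\big)
\]
in which the coefficients of $t,\dots,t^{p-1}$ have their entries in
$\ko_{X_{\bar A}}(-D)$.
\end{lemma}

\begin{proof}
By versality the above first order deformation is induced by a lift
$R\to A[\varepsilon]$ of $R\to A$. This lift factors through
$P/J_{N+1}$, and it is given by a $W$-derivation $v\colon P\to A$ with
$v(J)=0$. So there are matrices $b_i$ over $A[U_i]$ with
\[
\eta_{ij}=v(\tg_{ij})+b_i\,g_{ij}-g_{ij}\,b_j .
\]
Lift the $b_i$ to $P[U_i]$, and lift $v$ to a derivation
$\widetilde v=\sum v_i\,\partial/\partial x_i$ of $P$. We let
$\widetilde v$ act on Laurent polynomials through their coefficients.
Since $\widetilde v(J)\subset I_1$, we have
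\begin{equation}\label{ideals}
\widetilde v(I_n)\subset I_{n+1}\qquad\text{for }0\le n\le p-2 .
\end{equation}
Define operators on matrices by
$\nabla_{ij}(a)=\widetilde v(a)+b_i\,a-a\,b_j$, and let $g_{ij}(t)$ be
the reduction modulo $I_{p-1}$ of
\[
\sum_{n=0}^{p-1}\frac{t^n}{n!}\,\nabla_{ij}^n(\tg_{ij}).
\]
The rule $\nabla_{il}(aa')=\nabla_{ij}(a)\,a'+a\,\nabla_{jl}(a')$ shows
that
\[
g_{ij}(t)\,g_{jl}(t)-g_{il}(t)
=\sum_{n=0}^{p-1}\frac{t^n}{n!}\,\nabla_{il}^n(o_{ijl})\pmod{t^p}.
\]
The coefficients of $o_{ijl}$ lie in $I_0$, so this sum vanishes over
$\bar A$ by \eqref{ideals}.

Finally, lift $\eta_{ij}$ to a matrix $\widetilde\eta_{ij}$ with entries
in $\ko_{X_P}(-D)$. Then
$\nabla_{ij}(\tg_{ij})\equiv\widetilde\eta_{ij}$ modulo $I_1$. By
\eqref{ideals} it follows that
$\nabla_{ij}^n(\tg_{ij})\equiv\nabla_{ij}^{n-1}(\widetilde\eta_{ij})$
modulo $I_n$ for $1\le n\le p-1$. The operator $\nabla_{ij}$ preserves
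the matrices with entries in $\ko(-D)$, and the lemma follows.
\end{proof}

\section{The $p$-derivative of an equation}

We keep the notation of section 4. We extend $\varphi$ and $\delta$ to
the rings $P[U_{i_0\dots i_n}]$ by letting $\varphi$ raise the monomials
in $T$ to the $p$-th power, and we apply $\delta$ to matrices entry by
entry. Let $\gamma(g,\eta)\in A[U_{0123}]$ be the value of the cocycle
$\gamma$ of section 3 on the matrices $g_{ij}$ and $\eta_{ij}$.

\begin{proposition}\label{formula}
In $A$ we have $\delta(f)=-\ct\gamma(g,\eta)$.
\end{proposition}

\begin{proof}
Recall that
\[
\delta(a+b)-\delta(a)-\delta(b)\in(ab),\qquad
\delta(ab)=a^p\delta(b)+b^p\delta(a)+p\,\delta(a)\delta(b).
\]
If $a$ has its coefficients in $J_N$ and $b$ is arbitrary, this gives
\begin{equation}\label{rules}
\delta(a+b)\equiv\delta(a)+\delta(b),\qquad
\delta(ab)\equiv b^p\,\delta(a)\pmod{I_1}.
\end{equation}
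Hence $\delta$ induces an additive, Frobenius-linear map
$M[U_{0123}]\to A[U_{0123}]$. It sends $\sum a_mT^m$ to
$\sum\delta(a_m)T^{pm}$ and therefore commutes with $\ct$. Applying it
to the identity of lemma \ref{dual} we obtain
\begin{equation}\label{deltaf}
\delta(f)=\ct\Tr_{g^{(p)}}\big(\delta(o)\cup\eta^{(p)}\big)
\quad\text{in }A .
\end{equation}

Next we compute $\delta(o)$. For matrices $a,b$ we have
$\varphi(a)=a^{(p)}+p\,\delta(a)$ and $\varphi(ab)=\varphi(a)\varphi(b)$.
Therefore
\[
\delta(ab)\equiv\delta(a)\,b^{(p)}+a^{(p)}\delta(b)-w(a,b)\pmod p .
\]
Apply this to $\tg_{ij}\tg_{jl}=\tg_{il}+o_{ijl}$ and use \eqref{rules}.
Over $A$ the result is
\[
\delta(o)=\partial_{g^{(p)}}\big(\delta(\tg)\big)-w .
\]
Since $\eta^{(p)}$ is a cocycle, \eqref{deltaf} becomes
\[
\delta(f)=\ct\partial\,\Tr_{g^{(p)}}\big(\delta(\tg)\cup\eta^{(p)}\big)
-\ct\gamma(g,\eta).
\]
The $2$-cochain $\Tr_{g^{(p)}}(\delta(\tg)\cup\eta^{(p)})$ consists of
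sections of $\ko(-D)$ over the triple intersections. So the first term
is zero.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}, (1)]
By section 2 we may assume that $R$ is versal for a vector bundle. Let
$g_{ij}(t)$ be as in lemma \ref{flow} and let $h$ be as in proposition
\ref{key}. Over $\bar A$, the element $\gamma(g,\eta)$ is the
alternating sum of the four functions
\[
h\big(g_{ij}(t),g_{jl}(t)\big)\ \in\ \bar A[U_{ijl}] .
\]
As $h$ has positive weight, it lies in the ideal generated by the
entries of the coefficients of $t,\dots,t^{p-1}$. By lemma \ref{flow}
the four functions are thus sections of $\ko(-D)$, and they have no
constant term. Proposition \ref{formula} now shows that $\delta(f)$
vanishes in $\bar A$, that is,
\[
\delta(f)\in pP+J+(\partial^\alpha f:1\le|\alpha|\le p-1)+\fm^{N+2-p}.
\]
This holds for all $N\ge p$, and Krull's intersection theorem gives (1).
\end{proof}

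\section{The excluded singularities}

Put $q=p^2$ and $Q=p^3$, and let $n\ge 2Q-1$. We test condition (1) in
the algebra
\[
L=k[y_1,\dots,y_n]/(y_1^2,\dots,y_n^2)
\]
modulo the homogeneous ideal $\fa=(e_1,\dots,e_{Q-1})$. The mechanism is
that of N.~Koblitz's example of an ideal without divided powers, see
\cite[section 3]{BO}.

\begin{lemma}\label{symm}
The element $e_Q$ of $L$ does not lie in $\fa$.
\end{lemma}

\begin{proof}
Setting the remaining variables equal to zero, we may assume $n=2Q-1$.
Let $\ell$ be the linear form on $L$ which takes the value $1$ on each
squarefree monomial. By Lucas' theorem
$\ell(e_Q)=\binom{2Q-1}{Q}=1$ in $k$.

The part of degree $Q$ of $\fa$ is spanned by the products $m\,e_j$,
where $1\le j<Q$ and $m$ is a squarefree monomial of degree $Q-j$.
Exactly $Q+j-1$ variables do not occur in $m$. So, again by Lucas'
theorem,
\[
\ell(m\,e_j)=\binom{Q+j-1}{j}=\binom{j-1}{j}=0\quad\text{in }k .\qedhere
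\]
\end{proof}

Let $F=e_q+\sum y_i^{p+1}h_i$ be as in theorem \ref{main}, and let
$\widetilde F\in W[y]$ be obtained from $F$ by lifting the forms $h_i$.

\begin{lemma}\label{images}
In $L$ the following holds.
\begin{enumerate}
\item[(i)] $\partial^\alpha F\in\fa$ for $0\le|\alpha|\le p-1$.
\item[(ii)] $\delta(\widetilde F)$ is a non-zero scalar multiple of
$e_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A derivative of order at most $p-1$ of $y_i^{p+1}h_i$ is divisible
by $y_i^2$, so only $e_q$ contributes. A non-zero derivative of order
$j$ of $e_q$ is the elementary symmetric polynomial of degree $q-j$ in
the variables outside a set $S$ of $j$ variables. In $L[\tau]$ we have
\[
\prod_{i\notin S}(1+y_i\tau)
=\prod_{i\in S}(1-y_i\tau)\cdot\prod_{i=1}^n(1+y_i\tau).
\]
Hence this derivative lies in the ideal $(e_{q-2j},\dots,e_{q-j})$. That
ideal is contained in $\fa$, because $q-2j\ge p^2-2p+2>0$ and $q<Q$.

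(ii) We may compute in the torsion-free ring
$W[y]/(y_1^2,\dots,y_n^2)$, on which $\varphi$ acts by $\varphi(y_i)=0$.
There $\widetilde F=e_q$ and $\varphi(e_q)=0$, so
\[
\delta(\widetilde F)=-\frac{e_q^{\,p}}{p}=-\frac{Q!}{p\,(q!)^p}\;e_Q .
\]
The $p$-adic valuations of $Q!$ and $(q!)^p$ are $p^2+p+1$ and $p^2+p$.
Thus the coefficient is a unit.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}, (2) and (3)]
(2) A power series ring over $R$ is again versal. So we may assume, for
a contradiction, that $k[[y]]/(F)$ is a retract of $R/pR$ itself. Lift
the presentation of $R/pR$ given by lemma \ref{retract} to a
presentation $R=W[[y,z]]/J$. Then $J$ contains an element
$f=\widetilde F+pc$, and the substitution $z=0$ maps $J$ into
$(p,\widetilde F)$. We have
\[
\delta(f)\equiv\delta(\widetilde F)+c^p,\qquad
\partial^\alpha f\equiv\partial^\alpha\widetilde F\pmod p .
\]
Now map $W[[y,z]]$ to $L$ by putting $z=0$. By lemma \ref{images}, (i),
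the ideal in statement (1) is mapped into $\fa$. The element $c^p$ is
mapped to a constant, because $y_i^p=0$ in $L$. So (1) and lemma
\ref{images}, (ii), give $e_Q\in k+\fa$. Since $\fa$ is homogeneous,
$e_Q\in\fa$, contrary to lemma \ref{symm}.

The linear system spanned by $e_q$ and all the forms $y_i^{p+1}h_i$
contains the monomials $y_i^{q-1}y_j$, because $q-1\ge p+1$. It is
therefore very ample, and its general member is smooth by Bertini's
theorem. Up to a scalar, a general member is one of the forms $F$.

(3) Choose a smooth $F$ with coefficients in $\overline\F_p$. The cone
$\{F=0\}$ is then defined over a finite field, and its vertex is an
isolated hypersurface singularity of finite type over $\F_p$. The Galois
conjugates of $F$ have the same shape as $F$.

Suppose that this singularity type occurs, up to retraction, on one of
the spaces in question. After enlarging $k$ we may assume that all
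points involved are $k$-rational. A smooth morphism changes the
completed local ring only by adjoining variables. So $k[[y]]/(F)$ is a
retract of a power series ring over a completed local ring of that
space. For $\Hilb(\P^3_k)$ and for the versal deformation spaces of
sheaves this contradicts (2).

Finally, the completed local ring of the Hilbert scheme of a smooth
threefold at a finite subscheme depends only on the embedding of the
subscheme into its formal neighbourhood. Hence it is also a completed
local ring of $\Hilb(\P^3_k)$, and (2) applies again.
\end{proof}

{\bf Remark:} The theorem constrains the scheme structure of the whole
deformation space. It says nothing about the singularities of the
reduced subscheme or of a single irreducible component, since both
lemmas of section 4 use versality.

\begin{thebibliography}{99}

\bibitem{BO} P.~Berthelot, A.~Ogus, {\sl Notes on crystalline
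cohomology}, Princeton University Press, 1978.

\bibitem{BSS} R.~Bott, H.~Shulman, J.~Stasheff, {\sl On the de Rham
theory of certain classifying spaces}, Adv. Math. 20 (1976), 43--56.

\bibitem{DT} S.~K.~Donaldson, R.~P.~Thomas, {\sl Gauge theory in higher
dimensions}, in: The geometric universe, Oxford University Press, 1998,
31--47.

\bibitem{FS} E.~M.~Friedlander, A.~Suslin, {\sl Cohomology of finite
group schemes over a field}, Invent. Math. 127 (1997), 209--270.

\bibitem{Hes} L.~Hesselholt, {\sl The tower of $K$-theory of truncated
polynomial algebras}, J. Topol. 1 (2008), 87--114.

\bibitem{HM} L.~Hesselholt, I.~Madsen, {\sl Cyclic polytopes and
$K$-theory of truncated polynomial algebras}, Invent. Math. 130 (1997),
73--97.

\bibitem{Jel} J.~Jelisiejew, {\sl Pathologies on the Hilbert scheme of
points}, Invent. Math. 220 (2020), 581--610.

\bibitem{vdK} W.~van der Kallen, {\sl Cohomology with Grosshans graded
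coefficients}, arXiv:math/0108066.

\bibitem{Katz} N.~M.~Katz, {\sl Nilpotent connections and the monodromy
theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39
(1970), 175--232.

\bibitem{Kle} J.~O.~Kleppe, {\sl The Hilbert scheme of space curves of
small diameter}, Ann. Inst. Fourier 56 (2006), 1297--1335.

\bibitem{MDP} M.~Martin-Deschamps, D.~Perrin, {\sl Sur la classification
des courbes gauches}, Ast\'erisque 184--185 (1990).

\bibitem{Mum} D.~Mumford, {\sl Further pathologies in algebraic
geometry}, Amer. J. Math. 84 (1962), 642--648.

\bibitem{Sca} F.~Scavia, {\sl The lifting problem for Galois
representations of global fields}, arXiv:2611.17255.

\bibitem{Sch} M.~Schlessinger, {\sl Functors of Artin rings}, Trans.
Amer. Math. Soc. 130 (1968), 208--222.

\bibitem{Stacks} The Stacks Project, chapter {\sl Formal Deformation
Theory}, section {\sl Minimal versal formal objects}.

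\bibitem{Tot} B.~Totaro, {\sl Hodge theory of classifying stacks}, Duke
Math. J. 167 (2018), 1573--1621; arXiv:1703.03545.

\bibitem{Vak} R.~Vakil, {\sl Murphy's law in algebraic geometry:
badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590;
arXiv:math/0411469.

\bibitem{Zda} M.~Zdanowicz, {\sl Liftability of singularities and their
Frobenius morphism modulo $p^2$}, Int. Math. Res. Not. (2018),
4513--4577.

\end{thebibliography}

\end{document}
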